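\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HF}{HF^{\mathrm{loc}}}
\newcommand{\HM}{HM^{\mathrm{loc}}}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Sharpness of the local Floer inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An isolated fixed point of a symplectic map cannot be removed by a local Hamiltonian perturbation if its local Floer homology is non-zero. We prove the converse for smooth maps in dimension at least six, and for analytic maps in every dimension. More precisely, in dimension at least six an isolated fixed point splits into exactly as many non-degenerate fixed points as its integral local Floer homology requires. The same holds for isolated intersections of Lagrangians of dimension at least six. The perturbations have arbitrarily small support. In general they cannot be $C^1$-small, because the corresponding statement for critical points of functions is false.

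\medskip
\noindent{\em AMS Subject Class:} 53D40, 37J12, 37B30, 57R70
\end{abstract}

\maketitle

\section{Introduction}

This paper determines how far an isolated fixed point of a symplectic map can be simplified by a perturbation with small support. Section~\ref{sec:blocks} treats the topology of a neighborhood of an isolated critical point. In Section~\ref{sec:slow} modifications of a function are realized by perturbations of its Hamiltonian flow, and Section~\ref{sec:auto} reduces a general fixed point to this autonomous situation. The main construction, which removes an obstruction coming from the fundamental group, is in Section~\ref{sec:discs}. It is adapted to Lagrangian intersections in Section~\ref{sec:lag}. Section~\ref{sec:low} deals with low dimensions and with $C^1$-small perturbations, and Appendix~\ref{sec:lower} contains the lower bound. The remainder of the introduction states the results.

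\subsection{Local Floer homology}

Let $\phi$ be a smooth symplectic diffeomorphism, defined near a point $p$ of a symplectic manifold $M$, with $p$ as an isolated fixed point. Its \emph{local Floer homology} $\HF_*(\phi,p)$ is a finitely generated graded abelian group, cf.~\cite{floer1,floer2,ginzburg,gg}. We use integer coefficients, and all isomorphisms are understood up to a shift of degree. Two standard properties are needed, see also \cite[Section 5.3]{lsv}.
\begin{enumerate}
\item[(LF1)] The group is constant along a path of symplectic maps that have $p$ as their only fixed point in a fixed neighborhood.
\item[(LF2)] Identify a neighborhood of $(p,p)$ symplectically with a part of the cotangent bundle of the diagonal, so that the graph of $\phi$ becomes the graph of $dF$. Then $\HF_*(\phi,p)$ is the local Morse homology $\HM_*(F,p)$ of the \emph{generating function} $F$.
\end{enumerate}
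The reader may take (LF2) as the definition. Local Morse homology is recalled in Section~\ref{sec:blocks}.

For a finitely generated graded abelian group $H$ put
$$
\mu(H)=\sum_k\bigl(\rank H_k+2\,t_k\bigr),
$$
where $t_k$ is the least number of generators of the torsion subgroup of $H_k$. This is the least rank of a free chain complex with homology $H$.

\begin{definition}
For an open set $U$, let $\Ham_c(U)$ be the group of time-one maps of time-dependent Hamiltonians with compact support in $U$. A \emph{perturbation of $\phi$ in $U$} is a map $\phi\circ\psi$ with $\psi\in\Ham_c(U)$. It is \emph{non-degenerate} if all its fixed points in $U$ are. The fixed point $p$ is \emph{removable} if for every sufficiently small neighborhood $U$ of $p$ some perturbation in $U$ has no fixed point in $U$.
\end{definition}

\subsection{The minimal number of fixed points}

For smooth maps, a classical theorem of Hopf says that an isolated fixed point can be removed if and only if its index vanishes. The index of a symplectic fixed point is, up to sign, the Euler characteristic of $\HF_*(\phi,p)$, and the whole group is an obstruction. The symplectic counterpart of Hopf's theorem would say that there is no further obstruction.

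On surfaces, the removal of fixed points of index zero was treated by Simon and Titus~\cite{simontitus} for differentiable maps and by Slaminka~\cite{slaminka} for area preserving homeomorphisms. As far as we know, the question has remained open in all higher dimensions. There is a reason to doubt it. The least number of critical points into which an isolated critical point of a function splits is not determined by homology, since fundamental groups of nearby level sets intervene, cf.~King~\cite{king} and Section~\ref{sec:low}. We show that this obstruction disappears under Hamiltonian perturbations.

\begin{theorem}\label{thm:main}
Let $p$ be an isolated fixed point of a smooth symplectic map $\phi$, and let $\dim M\geq 6$. For every sufficiently small neighborhood $U$ of $p$, the least number of fixed points in $U$ of a non-degenerate perturbation of $\phi$ in $U$ equals $\mu\bigl(\HF_*(\phi,p)\bigr)$. In particular $p$ is removable if and only if $\HF_*(\phi,p)=0$.
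\end{theorem}

Nothing is assumed about $D\phi(p)$, and the fixed point may be degenerate to infinite order. Applying the theorem at each fixed point gives a global statement.

\begin{corollary}
Let $\phi$ be a Hamiltonian diffeomorphism with finitely many fixed points of a closed symplectic manifold of dimension at least six. Then $\phi$ is a $C^0$-limit of non-degenerate Hamiltonian diffeomorphisms with exactly $\sum_p\mu\bigl(\HF_*(\phi,p)\bigr)$ fixed points.
\end{corollary}

\subsection{Low dimensions and $C^1$-small perturbations}

For analytic maps the criterion for removability needs no restriction on the dimension.

\begin{theorem}\label{thm:analytic}
An isolated fixed point of a real analytic symplectic map is removable if and only if its local Floer homology vanishes.
\end{theorem}

Two questions are left open, both in dimension four: the criterion for maps that are only smooth, and the exact count. The next result shows that the size of the perturbations in Theorem~\ref{thm:main} cannot be measured in the $C^1$-topology.

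\begin{proposition}\label{prop:c1}
In every even dimension $m\geq6$ there is a symplectic map $\phi$ with a removable isolated fixed point such that every symplectic map $C^1$-close to $\phi$ has a fixed point.
\end{proposition}

\subsection{Lagrangian intersections}

Let $p$ be an isolated intersection point of Lagrangian submanifolds $L_0$ and $L_1$. In a suitable chart $L_0$ is the zero section of $T^*\R^m$ and $L_1$ is the graph of $dF$. The local Floer homology $\HF_*(L_0,L_1,p)$ is then $\HM_*(F,p)$.

\begin{theorem}\label{thm:lag}
Let $\dim L_0\geq6$. For every sufficiently small neighborhood $U$ of $p$, the least number of points of $L_0\cap\psi(L_1)\cap U$, over all $\psi\in\Ham_c(U)$ for which this intersection is transverse, equals $\mu\bigl(\HF_*(L_0,L_1,p)\bigr)$.
\end{theorem}

\subsection{The method and related work}

We first arrange that $\phi$ is the time-one map of a slow autonomous Hamiltonian. Away from the fixed point, $\phi$ does not determine this Hamiltonian. We use this freedom to find a second Hamiltonian whose zero level contains discs that the zero level of the first does not contain, and which still generates $\phi$ near these discs. The discs kill the fundamental groups, so that Smale's theory of minimal Morse functions applies.

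The closest recent work concerns global counts. Bai and Xu~\cite{baixu} proved an integral lower bound for closed manifolds, and the preprint~\cite{openai} gives a Hamiltonian diffeomorphism with fewer non-degenerate fixed points than the stable Morse number. Jiao and Yuan~\cite{jiaoyuan} go in the direction opposite to ours: they merge non-degenerate fixed points into degenerate ones, using auxiliary autonomous Hamiltonians along trees. Our Lemma~\ref{lem:linear} extends one of their lemmas to degenerate fixed points.

\section{Blocks around an isolated critical point}\label{sec:blocks}

\subsection{Pieces and blocks}

Let $G$ be a smooth function on an $m$-manifold with an isolated critical point $p$, and let $G(p)=0$. A \emph{piece} for $G$ is a compact neighborhood $Z$ of $p$ in $G^{-1}(0)$ that contains no other critical point and is bounded by a smooth hypersurface $\partial Z$ of the regular part of the level.

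Choose a compact domain $N$ with smooth boundary transverse to $G^{-1}(0)$, such that $N\cap G^{-1}(0)=Z$ and $N\cap\Crit G=\{p\}$. For small $\epsilon>0$ we call
$$
W=W_\epsilon=N\cap\{|G|\leq\epsilon\}
$$
a \emph{block} of $Z$. It is a cobordism between its \emph{faces} $V_\pm=W\cap\{G=\pm\epsilon\}$. The rest of its boundary is a \emph{side} $\partial Z\times[-\epsilon,\epsilon]$, on which $G$ is the second coordinate. For $\epsilon'<\epsilon$ the block $W_{\epsilon}$ is obtained from $W_{\epsilon'}$ by adding collars to the faces. The group
$$
\HM_*(G,p)=H_*(W,V_-)
$$
depends only on the germ of $G$, cf.~\cite{gromollmeyer,conley}.

Write $R=Z\setminus\{p\}$. Take a vector field $Y$ on $W$ that is tangent to the side, vanishes at $p$, and satisfies $dG(Y)>0$ elsewhere. Every orbit other than $p$ meets a face. The open set of points whose orbit meets $V_\pm$ deformation retracts onto $V_\pm$, and these two open sets intersect in $R\times[-\epsilon,\epsilon]$. Thus the flow embeds $R$ in both faces, and
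\begin{equation}\label{eq:cylinder}
W\setminus\{p\}\ \simeq\ \text{the double mapping cylinder of } V_-\leftarrow R\rightarrow V_+ .
\end{equation}
The level of a smooth function need not be a cone near $p$. The following lemma is what we need in place of a cone structure.

\begin{lemma}\label{lem:loops}
Let $m\geq3$. There are arbitrarily small pieces $Z$, with finitely many loops $c_1,\dots,c_l$ in $R$, that have the following property. After attaching $2$-cells along the $c_i$, the block $W$ and every component of $V_-$ and $V_+$ become simply connected.
\end{lemma}

\begin{proof}
Start with any piece. By \eqref{eq:cylinder} and the Mayer--Vietoris sequence, $H_*(R;\Z/2)$ is finite dimensional. Hence so is $H^1_c(R,\partial R;\Z/2)\cong H_{m-2}(R;\Z/2)$, and $R$ has finitely many ends. Replace $Z$ by the union of $p$ with disjoint connected closed neighborhoods of these ends. Then $W$ is connected, and $p$ has arbitrarily small neighborhoods in $Z$ that meet each component of $R$ in a connected set.

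Attach $2$-cells along generators of the fundamental groups of all components of $R$, and indicate the result by a prime. Consider a covering of $W'$. It is trivial over each component of $R$, so a section over a small neighborhood of $p$ extends over $Z$. It then extends over a neighborhood of $Z$, which contains some $W_{\epsilon'}$, and therefore over $W$ and $W'$. Thus $W'$ is simply connected, and so is $W'\setminus\{p\}$.

The latter space is homotopy equivalent to the double mapping cylinder of $V_-'\leftarrow R'\rightarrow V_+'$, and the components of $R'$ are simply connected. By van Kampen's theorem the fundamental group of each component of $V'_\pm$ is a free factor of $\pi_1(W'\setminus\{p\})$, hence trivial. Finitely many of the cells suffice, because $W$ and $V_\pm$ are compact manifolds.
\end{proof}

\subsection{Minimal Morse functions}

We use Smale's theorem in the following form, see~\cite{smale} and \cite[Chapter 5]{wall}. Its proof takes place in the interior of the level sets, so a product side plays no role.

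\begin{theorem}[Smale]\label{thm:smale}
Let $(W;V_-,V_+)$ be a compact cobordism of dimension at least six with a product side. Suppose that $W$ is simply connected and that each face is empty or simply connected. Then $W$ is obtained from a collar of $V_-$ by attaching exactly $\mu(H_*(W,V_-))$ handles away from the side.
\end{theorem}

\begin{corollary}\label{cor:smale}
Let $m\geq6$, and suppose that a block $W$ and all components of its faces are simply connected. Then there is a Morse function on $W$ that equals $G$ near $\partial W$ and has exactly $\mu(\HM_*(G,p))$ critical points.
\end{corollary}

\begin{proof}
If one face is empty, the other is connected by \eqref{eq:cylinder}, and Theorem~\ref{thm:smale} applies. Otherwise let $V_\pm$ have $k_\pm+1$ components, and join these by $k_\pm$ arcs in $W$, all disjoint. The arcs form bases of $H_1(W,V_\pm)$. Their neighborhoods are $k_-$ handles of index $1$ and $k_+$ handles of index $m-1$. The cobordism that remains between them satisfies the hypotheses of Theorem~\ref{thm:smale}. By the exact sequence of a triple and Lefschetz duality, its homology is $H_*(W,V_-)$ with the groups $\Z^{k_-}$ and $\Z^{k_+}$ in degrees $1$ and $m-1$ deleted.
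\end{proof}

\section{Slowing down an autonomous Hamiltonian}\label{sec:slow}

In Sections~\ref{sec:slow} to~\ref{sec:discs} we work in a Darboux ball $U\subset\R^m$ around $p=0$ that contains no other fixed point. We write $X_H=J\nabla H$ for the Hamiltonian vector field and $\phi_H^t$ for its flow. Recall Yorke's estimate~\cite{yorke}: a non-constant $T$-periodic orbit $z$ of a vector field $X$ satisfies
\begin{equation}\label{eq:yorke}
T\max_t\|DX(z(t))\|\geq2\pi .
\end{equation}
This is Wirtinger's inequality for $\dot z$.

\begin{definition}\label{def:model}
Let $G$ be a compactly supported function on $\R^m$ with a piece $Z$. For a set $A$ put $A^-=\bigcup_{0\leq t\leq1}\phi_G^{-t}(A)$. The pair $(G,Z)$ is a \emph{model} for $\phi$ if $Z$ has a neighborhood $O$ such that
\begin{enumerate}
\item[(M1)] $O^-\subset U$ and $\phi=\phi_G^1$ on $O^-$;
\item[(M2)] no non-constant periodic orbit of $G$ of period at most $2$ meets $O$.
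\end{enumerate}
\end{definition}

No relation between $\phi$ and $G$ is required elsewhere, and $G$ need not be $C^2$-small.

\begin{proposition}[Realization]\label{prop:real}
Let $(G,Z)$ be a model for $\phi$. For all small $\epsilon$ the block $W=W_\epsilon$ has the following property. If $G'-G$ is supported in the interior of $W$, then for all small $\delta>0$ there is a perturbation $\phi'$ of $\phi$ in $U$ with
$$
\phi'=\phi^1_{\delta G'}\ \text{ on } W,\qquad \Fix\phi'\cap U=\Crit G'\cap W .
$$
If $G'$ is Morse on $W$, then $\phi'$ is non-degenerate.
\end{proposition}

\begin{proof}
We may assume that $p$ is the only critical point of $G$ in $O$. Near $\partial Z$ choose a product neighborhood $\partial Z\times(-1,1)\times(-\epsilon_0,\epsilon_0)\subset O$, with last coordinates $(r,G)$, in which $N=\{r\leq0\}$. Let $\gamma(r)\in[0,1]$ be smooth, equal to $0$ for $r\leq1/4$ and to $1$ for $r\geq1/2$. For $\epsilon_0$ small we obtain a smooth function $\beta$ on $\{|G|<\epsilon_0\}$ by setting $\beta=1-\gamma^4$ in the product neighborhood, $\beta=1$ on the rest of $N$, and $\beta=0$ elsewhere.

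Fix a function $\theta$ on $\R$ with $\theta=0$ on $[-2,2]$ and $\theta(u)=u$ for $|u|\geq6$, whose derivative is at most $2$ and is the fourth power of a smooth function. For $0<\delta\leq1/2$ put
$$
\chi(u)=\delta u+(1-\delta)\,\epsilon\,\theta(u/\epsilon),\qquad H=G+\beta\cdot(\chi(G)-G).
$$
Then $H=\delta G$ on a neighborhood of $W$ that does not depend on $\delta$. Moreover $H=G$ outside $P=\supp\beta\cap\{|G|\leq6\epsilon\}$, and $P\subset O$ for small $\epsilon$. We have
\begin{equation}\label{eq:dH}
dH=a\,dG+b\,d\beta,\qquad a=1-\beta+\beta\chi'(G)\in[\delta,2],\qquad b=\chi(G)-G .
\end{equation}
Since $\beta$ depends only on $r$ where it is not locally constant, $p$ is the only critical point of $H$ in $P$.

We claim that for small $\epsilon$ and all $\delta$, every $1$-periodic orbit of $H$ that meets $P$ is constant. Below, $C$ denotes constants independent of $\epsilon$ and $\delta$. The fourth powers give
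\begin{equation}\label{eq:est}
|b|\leq C\epsilon,\qquad |\nabla\beta|\leq Ca^{3/4},\qquad\text{and}\qquad |\nabla a|\leq C\epsilon^{-1}a^{3/4}\ \text{ where } a\leq1/2 .
\end{equation}
For the last estimate, note that $a\leq1/2$ implies $\beta\geq1/2$, hence $\theta'(G/\epsilon)\leq4a$, and that $|\theta''|\leq C(\theta')^{3/4}$.

Suppose first that $a<\epsilon^3$ somewhere on the orbit. On $\{a\leq2\epsilon^3\}$, Equations~\eqref{eq:dH} and~\eqref{eq:est} give
$$
|X_H|\leq C\epsilon^3,\qquad|\nabla a|\leq C\epsilon^{5/4},\qquad\|DX_H\|\leq C\epsilon .
$$
By the first two bounds the orbit cannot leave this set in time $1$. By the third bound and \eqref{eq:yorke} it is constant.

Suppose next that $a\geq\epsilon^3$ on the whole orbit. Using $\int a\,dt$ as time, the orbit becomes a closed solution of
$$
\dot z=X_G(z)+(b/a)X_\beta(z),\qquad |(b/a)X_\beta|\leq C\epsilon^{1/4},
$$
with period $T\in(0,2]$. If the second term vanishes along it, the orbit is constant by (M2). Otherwise it passes through a point of $P$ with $1/4\leq r\leq 1/2$. If this happened for a sequence $\epsilon\to0$, a subsequence of these points would converge to some $z_0\in O$ with $X_G(z_0)\neq0$, and the periods would converge to some $T_0\in[0,2]$. If $T_0>0$, then $\phi_G^{T_0}(z_0)=z_0$, contrary to (M2). If $T_0=0$, then $0=T^{-1}\int_0^T\dot z$ converges to $X_G(z_0)$, again a contradiction. This proves the claim.

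Now fix $\epsilon$ and $G'$. Let $H'$ equal $\delta G'$ on $W$ and $H$ elsewhere. For small $\delta$, a $1$-periodic orbit of $H'$ that meets $W$ stays in the region where $H'=\delta G'$, and is constant by \eqref{eq:yorke}. Together with the claim, this shows that the $1$-periodic orbits of $H'$ meeting $P$ are exactly the critical points of $G'$ in $W$.

The map $\psi=\phi_G^{-1}\circ\phi^1_{H'}$ is generated by $(H'-G)\circ\phi_G^t$, which is supported in $P^-\subset U$. Put $\phi'=\phi\circ\psi$. Outside $P^-$ it equals $\phi$, and on $P^-$ it equals $\phi^1_{H'}$ by (M1). Every orbit of $H'$ starting in $P^-$ meets $P$ within time $1$. This gives the fixed points. At such a point $D\phi'=\exp(\delta JD^2G')$, which has no eigenvalue $1$ if $D^2G'$ is invertible and $\delta$ is small.
\end{proof}

\section{Reduction to an autonomous Hamiltonian}\label{sec:auto}

Fix a smooth function $\zeta$ with values in $[0,1]$, supported in the unit ball and equal to $1$ near $0$. Put $\zeta_r(z)=\zeta(z/r)$, and let $B_r$ be the ball of radius $r$.

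\subsection{The linear part}

For a non-degenerate fixed point, the following argument is essentially \cite[Lemma 2.3]{jiaoyuan}.

\begin{lemma}\label{lem:linear}
There is a path of perturbations of $\phi$ in $U$, all with the same fixed points as $\phi$, ending at a map whose derivative at $0$ is as close to the identity as we wish, in suitable linear symplectic coordinates. If $\phi$ is analytic near $0$, so is the final map.
\end{lemma}

\begin{proof}
Split $\R^m=E_1\oplus E_2$ symplectically so that $D\phi(0)=A_1\oplus A_2$, where $A_1$ is unipotent and $A_2-I$ is invertible. A unipotent symplectic matrix has symplectic conjugates arbitrarily close to $I$, cf.~\cite{ginzburg}. The set of symplectic matrices on $E_2$ without eigenvalue $1$ has two components, distinguished by the sign of $\det(A-I)$, see~\cite{cz}. Both have $I$ in their closure. It therefore suffices to move $A_2$ along a compact path in this set.

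Use a Euclidean norm for which the splitting is orthogonal, and put
$$
w(z)=(A_2-I)^{-1}\mathrm{pr}_2(\phi(z)-z),\qquad c=\|(A_2-I)^{-1}\|^{-1}.
$$
Then $Dw(0)=\mathrm{pr}_2$ and $|\phi(z)-z|\geq c|w(z)|$. For a quadratic form $q$ on $E_2$ let $K=\zeta_r\cdot q(w)$, with $r$ so small that $\|Dw\|\leq2$ on $B_r\subset U$. Then $|X_K|\leq C\|q\|\,|w|$, where $C$ does not depend on $\phi$ or $r$. Gronwall's inequality gives, for $z'=\phi_K^t(z)$ and $0\leq t\leq1$,
$$
|z'-z|\leq C\|q\|e^{2C\|q\|}\,|w(z')| .
$$
Assume that the constant on the right is less than $c$. If $\phi(z')=z$, it follows that $w(z')=0$, and then $z'=z$. So all maps $\phi\circ\phi_K^t$ have the same fixed points.

The derivative of $\phi\circ\phi_K^1$ at $0$ is $A_1\oplus A_2\exp(X_q)$. The allowed size of $q$ depends only on $c$, which is bounded below along the path. Hence finitely many such steps reach the end of the path. Each step preserves analyticity near $0$.
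\end{proof}

\subsection{The flow of the generating function}

A symplectic map $\phi$ that is $C^1$-close to the identity has a $C^2$-small generating function $F$, with $F(0)=0$, defined by
\begin{equation}\label{eq:gen}
\phi(z)-z=X_F\Bigl(\frac{z+\phi(z)}2\Bigr).
\end{equation}
Conversely, every function with small Hessian generates a symplectic map in this way, and its critical points are the fixed points. Comparing $\phi$ with the flow of $F$ is standard in local Floer theory~\cite{ginzburg,gg}. We need a version with compact support.

\begin{proposition}\label{prop:auto}
There is a perturbation of $\phi$ in $U$, with $0$ as its only fixed point in $U$, that has a model $(F,Z)$ with $\HM_*(F,0)\cong\HF_*(\phi,0)$. Here $Z$ is any sufficiently small piece. If $\phi$ is analytic near $0$, so is $F$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:linear} and (LF1) we may assume that \eqref{eq:gen} holds near $0$. After a cut-off, $F$ has compact support and $\|D^2F\|\leq\kappa$ everywhere, with $\kappa$ as small as we wish. The homology of $F$ is given by (LF2).

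Let $F_t$ be the generating function of $\phi_F^t$, for $0\leq t\leq1$. Then $\|D^2F_t\|\leq C\kappa$. Consider an orbit segment of $F$ of duration $t$ whose end points have midpoint $z$, and let $v$ be its maximal speed. It stays within distance $v$ of $z$, so its velocity differs from $X_F(z)$ by at most $\kappa v$. Hence $v\leq2|\nabla F(z)|$, and integration gives
$$
|\nabla F_t(z)-t\nabla F(z)|\leq2\kappa|\nabla F(z)| .
$$
The Hamilton--Jacobi equation $\partial_tF_t(z)=F\bigl(z+\frac12X_{F_t}(z)\bigr)$ now gives $|F_1-F|\leq C|\nabla F|^2$.

Put $F^s=F+s\,\zeta_r\cdot(F_1-F)$ for $0\leq s\leq1$. Since $|\nabla F|\leq\kappa r$ on $B_r$, we obtain
$$
|\nabla F^s-\nabla F|\leq C\kappa|\nabla F|,\qquad\|D^2F^s\|\leq C\kappa,
$$
with $C$ independent of $r$ and $\kappa$. For small $\kappa$ the functions $F^s$ therefore generate symplectic maps $\Phi_s$ that all have the same fixed points. They agree outside $B_{2r}$, and for small $r$ we have $\Phi_0=\phi$ on $B_{2r}$. The symplectic isotopy $\Phi_0^{-1}\Phi_s$ is compactly supported in the ball $U$, hence lies in $\Ham_c(U)$. The perturbation $\phi\circ\Phi_0^{-1}\Phi_1$ equals $\phi_F^1$ near $0$. This gives (M1) for small pieces, and (M2) follows from \eqref{eq:yorke}.
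\end{proof}

\section{Attaching discs to the zero level}\label{sec:discs}

\subsection{Discs and charts}\label{sec:charts}

Let $F$ be a function on $\R^m$, $m\geq6$, with $F(0)=0$, and let $B$ be an open ball around $0$ in which $0$ is the only critical point. Choose a piece $Z\subset B$ and loops $c_1,\dots,c_l$ as in Lemma~\ref{lem:loops}. We may assume that the loops are embedded, disjoint, and miss $\partial Z$. The following choices are made for each loop, and we omit the index.

The loop bounds a disc $d:\{x\in\R^2:|x|\leq1\}\to B\setminus\{0\}$. Put $f=F\circ d$. We choose $d$ so that it embeds the annulus $|x|\geq1/2$ in $Z\setminus\partial Z$ and then leaves the zero level, with $f>0$ just inside the circle $|x|=1/2$. By general position the discs are embedded and disjoint, and on $|x|<1/2$ they are transverse to $F^{-1}(0)$ and to $\partial Z$. Apart from the annulus, a disc thus meets $Z$ in finitely many circles and proper arcs.

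A generic vector field along the disc on which $dF$ equals $1$ is nowhere tangent to the disc. We use it as the first direction of a tubular neighborhood, and take $F$ as the corresponding coordinate. This gives a chart $e$, with coordinates $(x,s,y)\in\R^2\times\R\times\R^{m-3}$, defined near
$$
Q=\{|x|\leq1,\ |s-f(x)|\leq\rho,\ |y|\leq\rho\},
$$
such that $F\circ e=s$ and $e(x,f(x),0)=d(x)$.

Remove from $Z$ thin open tubes around the circles and arcs above, and around the annuli $d(\{1/2\leq|x|<4/5\})$. The latter tubes are taken to end at $|x|=4/5$. Call the resulting piece $Z_0$. After decreasing $\rho$, the sets $e(Q)$ are disjoint and
\begin{equation}\label{eq:Z0}
Z_0\cap e(Q)=e\bigl(Q\cap\{s=0,\ |x|\geq4/5\}\bigr).
\end{equation}

\begin{lemma}\label{lem:newpiece}
Let $\widehat Z$ be a piece for a function that agrees near $Z_0$ with a positive multiple of $F$. Suppose that $\widehat Z$ is obtained from $Z_0$ by attaching a $2$-handle along each circle $d(\{|x|=4/5\})$. Then the blocks of $\widehat Z$ satisfy the hypotheses of Corollary~\ref{cor:smale}.
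\end{lemma}

\begin{proof}
Away from the critical point a block is the product of the piece with an interval. So the new block and its faces are obtained from those of $Z$ by removing tubes and attaching $2$-handles. The cores of the tubes have codimension at least three, so their removal changes neither components nor fundamental groups. The attaching circles are homotopic to the $c_i$. Now apply Lemma~\ref{lem:loops}.
\end{proof}

The obvious candidate for the core of a handle is the flat disc $\{s=0,\ y=0\}$. It does not lie in $Q$. We move it into $Q$ by a symplectic map that commutes with the dynamics.

\subsection{A map commuting with a short translation}

Let $m\geq6$ be even, and write $y=(t,\xi,\eta,y')$. We give $\R^m$ the standard symplectic form $\omega_0$ for which Hamilton's equations read
$$
\dot x=J\nabla_xH,\quad \dot t=\partial_sH,\quad\dot s=-\partial_tH,\quad\dot\xi=\partial_\eta H,\quad\dot\eta=-\partial_\xi H,\quad \dot y'=J\nabla_{y'}H .
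$$
Let $T_\tau$ be translation by $\tau$ in the coordinate $t$. Extend $f$ by zero, and let $\sigma(x)$ be a smooth function equal to $1$ on $|x|\leq1/2$ and supported in $|x|<3/4$. The oscillation in the next lemma is a form of Nash's twisting, as used in symplectic geometry by Gromov~\cite[Section 3.4.2]{gromov}.

\begin{lemma}[Shifting]\label{lem:shift}
For every $\tau>0$ there is a symplectic diffeomorphism $j$ of $\R^m$ that commutes with $T_\tau$, preserves $t$ and $y'$, and is the identity on $|x|\geq3/4$. As $\tau\to0$, the points of $j(\{s=\xi=\eta=0\})$ satisfy uniformly
$$
s-f(x)=O(\tau),\qquad(\xi,\eta)=O(\sqrt\tau).
$$
\end{lemma}

\begin{proof}
Put $\vartheta=2\pi t/\tau$, and let $j$ be the time-one map of
$$
K=\sqrt\tau\,\bigl(\sigma(x)\,\eta\cos\vartheta-\pi^{-1}f(x)\,\xi\sin\vartheta\bigr).
$$
This function is invariant under $T_\tau$, is independent of $s$ and $y'$, and vanishes on $|x|\geq3/4$. With $(\xi,\eta)=\sqrt\tau\,(\xi_1,\eta_1)$ the remaining equations are
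\begin{gather*}
\dot\xi_1=\sigma\cos\vartheta,\qquad\dot\eta_1=\pi^{-1}f\sin\vartheta,\qquad
\dot s=2\pi\sigma\eta_1\sin\vartheta+2f\xi_1\cos\vartheta,\\
\dot x=\tau J\bigl(\eta_1\cos\vartheta\,\nabla\sigma-\pi^{-1}\xi_1\sin\vartheta\,\nabla f\bigr),
\end{gather*}
where $\vartheta$ is constant. The flow is complete. Start at $s=\xi=\eta=0$, and let $r\in[0,1]$ denote time. Then $\xi_1$ and $\eta_1$ are bounded, so $x$ moves by $O(\tau)$. Up to errors $O(\tau)$ we get $\xi_1=r\sigma\cos\vartheta$ and $\eta_1=r\pi^{-1}f\sin\vartheta$, and hence $\dot s=2r\sigma f=2rf$. At time $1$ this gives $s=f(x)+O(\tau)$.
\end{proof}

\subsection{The new model}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The lower bound is Proposition~\ref{prop:lower}. For the construction we may assume that $\phi$ has a model with Hamiltonian $F$ as in Proposition~\ref{prop:auto}. Let $W_0$ be a block for which Proposition~\ref{prop:real} holds. Choose a ball $B$ around $0$ with closure in the interior of $W_0$, and make the choices of Section~\ref{sec:charts} in $B$.

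Reversing a coordinate of $y$ if necessary, the charts $e$ preserve orientation. By the disc theorem~\cite[Chapter 8]{hirsch} there is a diffeomorphism $h$, compactly supported in $B\setminus\{0\}$, such that near $Q$ each $h\circ e$ is a dilation by a small factor $\lambda$ followed by a translation. Replace $F$ by $F\circ h^{-1}$, and $Z_0$ and $e$ by their images under $h$. By Proposition~\ref{prop:real}, for every small $\delta$ we may perturb $\phi$ so that
$$
\phi=\phi^1_{\delta F}\ \text{ on } W_0,\qquad\Fix\phi\cap U=\{0\}.
$$
In the charts the symplectic form is $\lambda^2\omega_0$, and $\phi$ is the translation $T_\tau$ with $\tau=\delta/\lambda^2$. Let $j$ be given by Lemma~\ref{lem:shift}.

Let $Q'$ be defined as $Q$ with $\rho/2$ in place of $\rho$. Since $j$ is the identity on $|x|\geq3/4$, there is a smooth function $\widehat G$ on $\R^m$ with
$$
\widehat G\circ e=\delta\,s\circ j^{-1}\ \text{ on each } Q',\qquad
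\widehat G=\delta F\ \text{ outside the sets } e(Q\cap\{|x|\leq3/4\}).
$$
For small $\delta$, Lemma~\ref{lem:shift} shows that $j$ maps the set
$$
\{|x|\leq4/5,\ |t|\leq\rho/4,\ s=\xi=\eta=0,\ y'=0\}
$$
into the interior of $Q'$. Having fixed $\delta$, choose $\rho'>0$ small. Let $\widehat Z$ be the union of $Z_0$ with the handles
$$
e\circ j\,\bigl(\{|x|\leq4/5,\ s=0,\ |y|\leq\rho'\}\bigr),
$$
with corners rounded. By \eqref{eq:Z0} the handles meet $Z_0$ exactly where $|x|=4/5$. So $\widehat Z$ is a piece for $\widehat G$ as in Lemma~\ref{lem:newpiece}.

We check that $(\widehat G,\widehat Z)$ is a model for $\phi$. The set $Z_0$ has positive distance from $e(Q\cap\{|x|\leq3/4\})$, independently of $\delta$. For small $\delta$, the orbits of $\widehat G$ starting near $Z_0$ are therefore orbits of $\delta F$ in $W_0$ during the times $[-2,2]$. This gives (M1) there, and (M2) follows from \eqref{eq:yorke}. Orbits starting near a handle stay in $e(Q')$ during these times, and the flow at time $r$ is $j\circ T_{r\tau}\circ j^{-1}$. The coordinate $t$ increases along it, which gives (M2). The time-one map is $j\circ T_\tau\circ j^{-1}=T_\tau=\phi$, which gives (M1).

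By Lemma~\ref{lem:newpiece} and Corollary~\ref{cor:smale}, each block of $\widehat Z$ carries a Morse function, equal to $\widehat G$ near the boundary, with $\mu(\HM_*(F,0))=\mu(\HF_*(\phi,0))$ critical points. A second application of Proposition~\ref{prop:real} gives a non-degenerate perturbation with exactly these fixed points.
\end{proof}

\section{Lagrangian intersections}\label{sec:lag}

The argument has the same two steps, realization and shifting. There are no periodic orbits to control.

\begin{proof}[Proof of Theorem~\ref{thm:lag}]
The lower bound is again Proposition~\ref{prop:lower}. We may assume that $p$ is the only intersection point in $U$.

By a \emph{Lagrangian model} we mean a function $G$ with a piece $Z$ on some $m$-manifold $\Omega$, together with a symplectic embedding $\iota$ into $U$ of a neighborhood of
$$
\{a\,dG(z):z\in Z,\ 0\leq a\leq2\}\subset T^*\Omega .
$$
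We require that, in this neighborhood, $\iota^{-1}(L_0)$ is the zero section and $\iota^{-1}(L_1)$ is the graph of $dG$.

Given a model, define $H$ and $H'$ as in the proof of Proposition~\ref{prop:real}. Choose the product neighborhood of $\partial Z$, then $\epsilon$, and finally $\delta$ small. By \eqref{eq:dH} and the bound $|b|\leq C\epsilon$, the segments from $dG$ to $dH'$ over $P$ lie in the domain of $\iota$. Cut off the fiberwise translation by $d(H'-G)$ outside a neighborhood of these segments. This gives an element of $\Ham_c(U)$ that replaces the graph of $dG$ by that of $dH'$. The new intersection points are the critical points of $G'$ in $W$, and they are transverse if $G'$ is Morse. By Corollary~\ref{cor:smale} it suffices to construct a model as in Lemma~\ref{lem:newpiece}.

Apply this first to the chart in which $L_1$ is the graph of $dF$, with $G'=G=F$. For every small $\delta$ we may then assume that $L_1$ is the graph of $\delta\,dF$ over a fixed ball $B$. Make the choices of Section~\ref{sec:charts}, and lift the charts $e$ to the cotangent bundles. Now let $t$ denote the momentum conjugate to $s$, let $\xi$ be the first coordinate of $y$, and let $\eta$ be its momentum. Then $L_1$ is the set where $t=\delta$ and all other momenta vanish.

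Choose functions $u,v$ supported in $(0,1)$ with $\int(u'v-uv')=2$. Define $k$ by $k(0)=0$ and $k'=1-\frac12(u'v-uv')$, so that $k(1)=0$. Let $j$ be the time-one map on $T^*\R^m$ of
$$
K=\delta\,k(t/\delta)f(x)+\sqrt\delta\,\bigl(\sigma(x)\,u(t/\delta)\,\eta-f(x)\,v(t/\delta)\,\xi\bigr),
$$
with the convention $\dot s=\partial_tK$ and $\dot\xi=\partial_\eta K$. It preserves $x$ and $t$, and is the identity on $|x|\geq3/4$. Near $t=0$ we have $K=tf(x)$, and near $t=\delta$ we have $K=(t-\delta)f(x)$. Hence $j$ preserves $L_0$ and $L_1$.

Start at a point where all coordinates other than $x$ and $t$ vanish, with $0\leq t\leq2\delta$. At time $r$ we have $\xi=r\sqrt\delta\,\sigma u$ and $\eta=r\sqrt\delta\,fv$, and therefore
$$
\dot s=f\cdot\bigl(k'+r(u'v-uv')\bigr).
$$
So the image under $j$ has $s=f(x)$, while $y$ and all momenta are $O(\sqrt\delta)$. For small $\delta$ it lies over $Q$, and the lifted chart takes it into $U$.

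Let $\Omega$ be a thin neighborhood of $Z_0$, glued by the charts $e$ along $|x|>3/4$ to thin neighborhoods of the flat discs $\{|x|\leq4/5,\ s=0,\ y=0\}$. Let $G$ be $\delta F$ on the first part and $\delta s$ on the others. Let $\iota$ be the inclusion over the first part, and $j$ followed by the lifted chart over the others. By \eqref{eq:Z0}, the map $\iota$ is injective on the segments $[0,2]\,dG$ over $Z_0$ and the flat discs. It is a local symplectomorphism, so it embeds a neighborhood of them. Thickening the discs to thin handles gives the required model.
\end{proof}

\section{Low dimensions and $C^1$-small perturbations}\label{sec:low}

\begin{proof}[Proof of Theorem~\ref{thm:analytic}]
By Theorem~\ref{thm:main} and Proposition~\ref{prop:lower}, it remains to remove a fixed point with $\HF_*=0$ in dimension $m=2$ or $m=4$. The function $F$ of Proposition~\ref{prop:auto} is analytic near $0$. If $N$ is a small round ball, the block $W$ is diffeomorphic to a ball after rounding corners, by Milnor's conic structure argument~\cite[\S11]{milnor}.

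Since $H_*(W,V_-)=0$, the face $V_-\subset\partial W=S^{m-1}$ is acyclic. For $m=2$ it is an arc. For $m=4$ it is bounded by a sphere, and is a ball by Alexander's theorem. By the disc theorem in $\partial W$, the cobordism $W$ is a product, compatibly with its side. So there is a function without critical points on $W$ that equals $F$ near $\partial W$. Apply Proposition~\ref{prop:real}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:c1}]
Embed in $S^{m-1}$ a finite acyclic $2$-complex with non-trivial fundamental group, for example a spine of the punctured Poincar\'e sphere. Let $A$ be a smooth regular neighborhood of it. The complement of $A$ is simply connected, because the codimension is at least three. Choose a function $g$ on $S^{m-1}$ with regular value $0$ and $A=\{g\leq0\}$, and put
$$
F(z)=e^{-1/|z|^2}g(z/|z|).
$$
The origin is the only critical point. Let $\phi$ be the map defined near $0$ by \eqref{eq:gen}. If $N$ is a small round ball, the block $W$ is star-shaped, $V_-$ is diffeomorphic to $A$, and $V_+$ is diffeomorphic to the closure of its complement. Hence $\HF_*(\phi,0)=0$, and $0$ is removable by Theorem~\ref{thm:main}.

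A symplectic map $C^1$-close to $\phi$ has a generating function $C^1$-close to $F$ on $W$. If the map has no fixed points, this function has no critical points. It can then be changed to equal $F$ near $\partial W$ without creating any. A gradient-like flow tangent to the side gives a diffeomorphism $V_-\cong V_+$. This is impossible, since the fundamental groups differ.
\end{proof}

\appendix

\section{The lower bound}\label{sec:lower}

For $C^1$-small perturbations the lower bound is part of the definition of local Floer homology. Our perturbations only have small support, so we include a proof. It holds in every dimension.

\begin{proposition}\label{prop:lower}
Let $U$ be a sufficiently small neighborhood of $p$, and let $\psi\in\Ham_c(U)$. If $L_0$ and $\psi(L_1)$ are transverse in $U$, they have at least $\mu(\HF_*(L_0,L_1,p))$ common points in $U$. Likewise, a non-degenerate perturbation of $\phi$ in $U$ has at least $\mu(\HF_*(\phi,p))$ fixed points in $U$.
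\end{proposition}

\begin{proof}
The graph of $\phi\circ\psi$ is the image of the graph of $\phi$ under a cut-off of $\psi^{-1}\times\mathrm{id}$, which lies in $\Ham_c(U\times\phi(U))$. By (LF2) it is enough to prove the first statement.

Let $W$ be a block for $F$. Extend $F$ from a neighborhood of $W$ to the sphere $S^m$, and let $U$ lie over the interior of $W$. The Lagrangian $L=\psi(\mathrm{graph}\,dF)\subset T^*S^m$ is Hamiltonian isotopic to the zero section, and equals the graph of $dF$ over a neighborhood of $\partial W$. By Sikorav's theorem~\cite{sikorav} it has a generating family $S:S^m\times\R^{k_-}\times\R^{k_+}\to\R$, with $S(z,v)=|v_+|^2-|v_-|^2$ for large $|v|$. Thus
$$
L=\{(z,\partial_zS):\partial_vS=0\},
$$
and transverse intersections of $L$ with the zero section correspond bijectively to non-degenerate critical points of $S$.

Let $D=D_-\times D_+$ be a product of large balls. Let $Y$ be a vector field on $W$, tangent to the side, with $dF(Y)>0$ near $\partial W$. Over a neighborhood of $\partial W$ we have $\partial_zS=dF$ wherever $\partial_vS=0$. So, for a large constant $C$, the function $S$ strictly increases along $Y+C\nabla_vS$ on that part of $W\times D$. Interpolate between this field and $\nabla S$ by a cut-off function of $z$.

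The negative of the resulting field is gradient-like, and its rest points are the critical points of $S$ over $W$. It is tangent to the side and leaves $W\times D$ through
$$
E=(V_-\times D)\cup(W\times\partial D_-\times D_+).
$$
It enters through the rest of the boundary. Hence $(W\times D,E)$ is an index pair. The rest points are hyperbolic and form a Morse decomposition, so this pair has a filtration whose quotients are homotopy spheres, one for each rest point, cf.~\cite{conley}. Therefore
$$
H_*(W\times D,E)\cong H_{*-k_-}(W,V_-)
$$
is the homology of a free chain complex with one generator for each intersection point in $U$.
\end{proof}

\end{document}
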